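\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[totalwidth=14cm,totalheight=20cm,hmarginratio=1:1]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Ent}{\mathrm{Ent}}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Monotonicity of length spectra]{Monotonicity of length spectra along rays of holomorphic differentials}
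\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hilbert length of every closed geodesic on a closed convex projective surface is strictly increasing along rays of cubic differentials in the $\SL(3,\R)$-Hitchin component. Along rays of quadratic differentials, we show that all lengths increase in anti-de Sitter manifolds and decrease in almost-Fuchsian manifolds. As applications, the entropy of the holonomy is strictly monotone along each of these rays, and each non-Fuchsian representation in the three families is the linear part of a proper affine action on the Lie algebra.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction and Main Results}

Let $S$ be a closed oriented surface of genus at least $2$. Several spaces of representations of $\pi_1(S)$ are parametrized by the bundle $\Q^n(S)$ of holomorphic $n$-differentials over Teichm\"uller space. Examples are the holonomies of globally hyperbolic anti-de Sitter manifolds for $n=2$ (\cite{Mess}, \cite{KS}), the $\SL(3,\R)$-Hitchin component for $n=3$ (\cite{Loftin01}, \cite{Labourie07}) and the $\SO_0(2,3)$-Hitchin component for $n=4$ (\cite{Labourie17}). In each case the differential is read off from a canonical equivariant surface. Ouyang and Tamburelli (\cite{OT}) used the metric induced on this surface to compactify the $\SO_0(2,3)$-Hitchin component, and proved that its volume entropy decreases along every ray $t\mapsto (X,tq)$.

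The induced metric, however, is only a substitute for the representation. It depends on $|q|$ alone, and its monotonicity follows from the maximum principle (\cite{DL}; see \cite{Hu} for what happens beyond cyclic Higgs bundles). The eigenvalues of the holonomy also depend on the phase of $q$, and are obtained by integrating a non-commutative differential equation. Their behavior has been determined at the origin of a ray (\cite{LW}) and at infinity (\cite{Loftin07}, \cite{LTW}, \cite{Reid}, \cite{Ma}). \\

In this paper we control the length spectrum of the representation itself along the entire ray. Given a linear representation $\rho$ and $\gamma\in\pi_1(S)$, we set
\[
\ell_\rho(\gamma)=\frac12\log\frac{\mu_{\max}(\rho(\gamma))}{\mu_{\min}(\rho(\gamma))}\ ,
\]
where $\mu_{\max}$ and $\mu_{\min}$ are the largest and the smallest modulus of an eigenvalue. An $\SL(3,\R)$-Hitchin representation is the holonomy of a convex projective structure on $S$ (\cite{CG}), and $\ell_\rho$ is then the length spectrum of the Hilbert metric. Our main result is the following:

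\begin{bigthm}\label{thmA}
Let $q\neq 0$ be a holomorphic cubic differential on a Riemann surface $X$, and let $\rho_t$ be the $\SL(3,\R)$-Hitchin representation associated to $(X,tq)\in\Q^3(S)$. There is a continuous function $\delta:(0,+\infty)\to(0,+\infty)$ such that
\[
\frac{d}{dt}\,\ell_{\rho_t}(\gamma)\geq \delta(t)\,\ell_{\rho_t}(\gamma)
\]
for every $\gamma\in\pi_1(S)$ and every $t>0$. In particular, the Hilbert length of every closed geodesic is strictly increasing in $t$.
\end{bigthm}

The closest earlier result is due to Tholozan (\cite{Tholozan}), who proved that the Hilbert length spectrum dominates that of the Blaschke metric, and hence that of the hyperbolic surface $X$. This compares $\rho_t$ with $\rho_0$, whereas Theorem \ref{thmA} compares any two points of the ray. Gupta (\cite{Gupta}) recently showed that Hilbert lengths are convex in suitable coordinates associated to a geodesic lamination, but there is no known description of the rays of cubic differentials in those coordinates. \\

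Quadratic differentials describe both maximal surfaces in anti-de Sitter space $\h^{2,1}$ and minimal surfaces in $\h^3$. In these two geometries the lengths move in opposite directions:

\begin{bigthm}\label{thmB}
Let $q\neq0$ be a holomorphic quadratic differential on $X$.
\begin{enumerate}[i)]
\item If $\rho_t$ is the holonomy of the anti-de Sitter manifold associated to $(X,tq)$, then $\frac{d}{dt}\ell_{\rho_t}(\gamma)\geq\delta(t)\,\ell_{\rho_t}(\gamma)$ for all $\gamma$ and all $t>0$.
\item If $\rho_t$, for $0\leq t<t_*$, is the holonomy of the almost-Fuchsian manifold associated to $(X,tq)$, then $\frac{d}{dt}\ell_{\rho_t}(\gamma)\leq-\delta(t)\,\ell_{\rho_t}(\gamma)$ for all $\gamma$ and all $0<t<t_*$.
\end{enumerate}
In both cases $\delta$ is a positive continuous function that does not depend on $\gamma$.
\end{bigthm}

In the anti-de Sitter case, the comparison with $\rho_0$ can be found in \cite{CTT}. In the almost-Fuchsian case, Sanders (\cite{Sanders}) proved the monotonicity of the entropy of the induced metric. \\

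Both proofs must deal with the following difficulty. The derivative of a length is an integral along the geodesic in which the differential appears with its phase, so the integrand has no sign. We correct it by the derivative of an explicit function of the geodesic. For quadratic differentials one integration by parts is enough. For cubic differentials the integrand also contains the gradient of the logarithmic derivative of the Blaschke metric along the ray, and we prove an estimate for this gradient whose constants do not depend on $S$, $X$ or $q$. \\

As a first application, we obtain the analogue of the entropy theorem of \cite{OT} for the entropy $\Ent(\rho)$ of the representation, that is, the exponential growth rate of the length spectrum $\ell_\rho$.

\begin{bigthm}\label{thmC}
Along every ray of convex projective or anti-de Sitter structures, $\Ent(\rho_t)$ decreases from $1$ to $0$, with negative derivative for all $t>0$. Along every ray of almost-Fuchsian structures, the Hausdorff dimension of the limit set has positive derivative for $t>0$. In particular, these functions have no critical points outside the Fuchsian locus.
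\end{bigthm}

The limits at infinity are due to Nie (\cite{Nie}) and Tamburelli (\cite{Tamburelli}). Theorem \ref{thmC} contains the rigidity theorems of Crampon for surfaces (\cite{Crampon}), of Glorieux and Monclair in $\h^{2,1}$ (\cite{GM}) and of Bowen for almost-Fuchsian groups (\cite{Bowen}). Our second application is to affine geometry.

\begin{bigthm}\label{thmD}
Let $\rho$ be a non-Fuchsian representation in one of the three families above, and let $\mathfrak g$ be $\mathfrak{sl}(3,\R)$, $\mathfrak{so}(2,2)$ or $\mathfrak{so}(3,1)$ accordingly. Then the cocycle tangent to the ray through $\rho$ defines a properly discontinuous affine action of $\pi_1(S)$ on $\mathfrak g$, with linear part $\Ad\circ\rho$.
\end{bigthm}

By contrast, a Hitchin representation into $\SL(n,\R)$ is never the linear part of a proper affine action on $\R^n$ (\cite{DZ}). The first proper affine actions of closed surface groups were found in \cite{DGK}. Bridgeman, Canary and Sambarino (\cite{BCS}) used bending to obtain proper affine actions, and to exclude critical points of the entropy, in explicit neighborhoods of the Fuchsian locus in quasi-Fuchsian space. \\

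The analogue of Theorem \ref{thmA} is false for the $\SO_0(2,3)$-Hitchin component, because of the first-order terms computed in \cite{LW}: see Proposition \ref{prop:quartic}. We do not know whether the entropy of those representations is monotone along rays.

\section{Background}

Given a holomorphic differential $q=q(\zeta)d\zeta^n$ and a conformal metric $g=e^{\psi}|d\zeta|^2$, we write $|q|_g^2=|q(\zeta)|^2e^{-n\psi}$. We denote by $\nabla$, $\Delta$ and $K$ the Levi-Civita connection, the Laplace--Beltrami operator and the curvature of $g$.

\subsection{Affine spheres}\label{sec:affine}
We refer to \cite{Wang}, \cite{Loftin01} and \cite{Labourie07} for this material. For each $(X,q)\in\Q^3(S)$ there is a unique conformal metric $g$, the \emph{Blaschke metric}, such that $K=-1+2|q|_g^2$. Let $C=\operatorname{Re}q$, which is a trace-free symmetric cubic form. There are a Hitchin representation $\rho:\pi_1(S)\to\SL(3,\R)$ and a $\rho$-equivariant embedding $f:\widetilde S\to\R^3$, the \emph{affine sphere}, such that the restriction $u$ to $f(\widetilde S)$ of any linear form satisfies
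\begin{equation}\label{eq:hess}
\nabla^2u=u\,g+C(\cdot,\cdot,\nabla u)\ .
\end{equation}
The map $f$ projects to a diffeomorphism from $\widetilde S$ onto a properly convex domain $\Omega\subset\R\mathbb P^2$.

If $\gamma\neq1$, then $\rho(\gamma)$ has eigenvalues $\mu_1>\mu_2>\mu_3>0$. The eigenlines of $\mu_1$ and $\mu_3$ are the endpoints of a chord of $\Omega$, called the \emph{axis} of $\gamma$. The eigenforms $u_+$ and $u_-$ with eigenvalues $\mu_1$ and $\mu_3$ define the tangent lines to $\partial\Omega$ at these endpoints (\cite{Goldman}). We can therefore choose $u_+$ and $u_-$ to be positive on $f(\widetilde S)$.

\subsection{Maximal and minimal surfaces}\label{sec:maximal}
We treat $\h^{2,1}$ and $\h^3$ together. In the first case we set $\epsilon=1$ and $(\cs,\sn)=(\cos,\sin)$, and in the second $\epsilon=-1$ and $(\cs,\sn)=(\cosh,\sinh)$. A conformal metric $g$ and a holomorphic quadratic differential $q$ with $K=-1+\epsilon|q|_g^2$ determine an equivariant spacelike surface of zero mean curvature. Its induced metric is $g$ and its second fundamental form is $g(B\cdot,\cdot)=\operatorname{Re}q$. The eigenvalues of $B$ are $\pm|q|_g$. In normal coordinates the ambient metric is
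\begin{equation}\label{eq:G}
G=-\epsilon\,d\sigma^2+g(A\cdot,A\cdot)\ ,\qquad A=\cs(\sigma)\,\mathrm{Id}+\sn(\sigma)B\ .
\end{equation}

If $\epsilon=1$, there is a unique such $g$ for every $(X,q)$, and one obtains all globally hyperbolic maximal anti-de Sitter structures on $S\times\R$ (\cite{KS}). If $\epsilon=-1$, the structure is called \emph{almost-Fuchsian} when $|q|_g<1$. For each $(X,q)$ with $q\neq 0$ there is a maximal path $(g_t,tq)$, $0\leq t<t_*$, of almost-Fuchsian structures issuing from the hyperbolic metric, and every almost-Fuchsian structure lies on one of these paths (\cite{Uhlenbeck}, \cite{Sanders}).

In both cases, define $\sigma_0\geq0$ by $\sn(\sigma_0)/\cs(\sigma_0)=\max_S|q|_g<1$. On a neighborhood of $S\times[-\sigma_0,\sigma_0]$ the operator $A$ is positive definite and the normal exponential map is an embedding. The image of $S\times[-\sigma_0,\sigma_0]$ contains the convex core (\cite{Uhlenbeck}, \cite{BS}, \cite{Seppi}). For each $\gamma\neq1$ it thus contains a closed spacelike geodesic of length $\ell_\rho(\gamma)$, whose lift joins the attracting and repelling points of $\rho(\gamma)$.

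\subsection{Rays of differentials}
The three settings correspond to $(n,\epsilon)=(3,1)$, $(2,1)$ and $(2,-1)$. Fix $q\neq0$ and let $g=g_t$ be the metric associated to $tq$. Then
\begin{equation}\label{eq:gauss}
K=-1+\epsilon\lambda^2\ ,\qquad\text{where}\quad \lambda=\sqrt{n-1}\,|tq|_g\ .
\end{equation}
From now on $t>0$, a dot denotes the derivative $t\,\partial_t$, and $w$ is the function on $S$ defined by $\dot g=wg$.

\begin{lemma}\label{lm:w}
We have $\lambda<1$. The metric $g_t$ depends smoothly on $t$, and
\begin{equation}\label{eq:w}
\Delta w=\big(2+2(n-1)\epsilon\lambda^2\big)w-4\epsilon\lambda^2\ .
\end{equation}
Moreover $\epsilon w>0$, and $w\leq 2/n$ if $\epsilon=1$.
\end{lemma}
\begin{proof}
Since $q$ is holomorphic, outside its zeros we have
\begin{equation}\label{eq:loglambda}
\Delta\log\lambda^2=2nK\ .
\end{equation}
If $\epsilon=1$, this gives $\lambda\leq1$ at a maximum point. The inequality is strict by the strong maximum principle, because $q$ has zeros. If $\epsilon=-1$, then $\lambda<1$ by assumption.

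A conformal variation $\dot g=wg$ gives $\dot K=-wK-\frac12\Delta w$, and the derivative of $\lambda^2$ is $(2-nw)\lambda^2$. Hence (\ref{eq:w}) is the linearization of (\ref{eq:gauss}). The coefficient of $w$ in (\ref{eq:w}) is positive, so the smooth dependence on $t$ follows from the implicit function theorem. The bounds on $w$ follow from the strong maximum principle.
\end{proof}

\subsection{Entropy}\label{sec:entropy}
The entropy of a representation is
\[
\Ent(\rho)=\limsup_{R\to+\infty}\frac1R\log\#\{[\gamma]\ |\ \ell_\rho(\gamma)\leq R\}\ ,
\]
where $[\gamma]$ runs over the conjugacy classes of $\pi_1(S)$. It equals $1$ on the Fuchsian locus, and for quasi-Fuchsian groups it is the Hausdorff dimension of the limit set (\cite{Bowen}). All representations above are projective Anosov, and we will use two consequences of this (\cite{BCLS}). First, the entropy is an analytic function of $\rho$. Second, the spectral projections of $\rho(\gamma)$ onto its top and bottom eigenlines are given by continuous functions on the space of pairs of distinct points of $\partial\pi_1(S)$, evaluated at the fixed points of $\gamma$.

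\section{Variation of the Blaschke metric}

In this section and the next, $n=3$. Our goal here is the following estimate. Its proof uses a $P$-function, in the spirit of Modica's gradient bound (\cite{Modica}).

\begin{prop}\label{prop:gradient}
At every point of $S$,
\[
|\nabla w|^2\leq 2w(2-w)\left(\frac85\,w-\lambda^2\right)\ .
\]
\end{prop}

We set $L=\lambda^2$ and $a(w)=2w(2-w)$, so that (\ref{eq:w}) reads
\begin{equation}\label{eq:w3}
\Delta w=2w-a'L\ .
\end{equation}
By (\ref{eq:loglambda}), the smooth function $J=\Delta L+6L(1-L)$ equals $|\nabla L|^2/L$ outside the zeros of $q$. Therefore $J\geq0$ and $|\nabla L|^2=LJ$ on all of $S$.

\begin{lemma}\label{lm:bochner}
Let $P=|\nabla w|^2+aL$, and let $H$ be the trace-free part of $\nabla^2w$. Then
\begin{align*}
\nabla P&=2H\nabla w+a\nabla L+2w\nabla w\ ,\\
\Delta P&=2|H|^2+aJ+(2+6L)|\nabla w|^2-6aL(1-L)+2w\Delta w\ .
\end{align*}
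\end{lemma}
\begin{proof}
The first identity follows from (\ref{eq:w3}). Since $K=L-1$ and $a''=-4$, the Bochner formula and the product rule give
\begin{align*}
\Delta|\nabla w|^2&=2|H|^2+(\Delta w)^2+(2+10L)|\nabla w|^2-2a'g(\nabla w,\nabla L)\ ,\\
\Delta(aL)&=aJ-6aL(1-L)+2a'g(\nabla w,\nabla L)+a'L\Delta w-4L|\nabla w|^2\ .
\end{align*}
The mixed terms cancel in the sum, and $(\Delta w)^2+a'L\Delta w=2w\Delta w$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gradient}]
By Lemma \ref{lm:w}, the function $w\,a(w)$ is positive on $S$. Let $\beta>0$ be the maximum of $P/(wa)$. We must show that $\beta\leq 8/5$. We set
\[
F(w)=\beta w\,a(w)=\beta(4w^2-2w^3)\ ,\qquad \phi=F'-2w\ ,
\]
and work at a point where $P-F(w)$ attains its maximum value $0$. There we have $|\nabla w|^2=F-aL$, hence $L\leq\beta w$. By Lemma \ref{lm:bochner}, we also have $\phi\nabla w=2H\nabla w+a\nabla L$. Because $H$ is symmetric and trace-free in dimension two, $|2H\nabla w|=\sqrt2\,|H||\nabla w|$. The Cauchy--Schwarz inequality gives
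\[
\phi^2|\nabla w|^2\leq\left(\sqrt2\,|H||\nabla w|+\sqrt{aJ}\sqrt{aL}\right)^2\leq(2|H|^2+aJ)\,F\ .
\]
Using Lemma \ref{lm:bochner} again, we find
\[
0\geq\Delta(P-F)\geq\left(2+6L-F''+\frac{\phi^2}{F}\right)(F-aL)-6aL(1-L)-\phi\,(2w-a'L)\ .
\]
The right-hand side is affine in $L$. Writing $\theta=\beta w$ and evaluating it at $L=0$ and $L=\theta$, we see that it equals
\[
w^2\left[12\theta^2-32(\beta-1)\theta+32\beta^2-48\beta+4+(8\beta+4)\left(1-\frac L\theta\right)\right]\ .
\]
Now $L\leq\theta$ and $12\theta^2-32(\beta-1)\theta\geq-\frac{64}3(\beta-1)^2$. We conclude that $8\beta^2-4\beta-13\leq0$, which forces $\beta<8/5$.
\end{proof}

We will use the estimate in the following form.

\begin{cor}\label{cor:gradient}
We have $|\nabla w|^2\leq\frac{39}{10}w^2+w(1-w)(1-\lambda)$.
\end{cor}
\begin{proof}
Maximizing over $\lambda$, we get
\[
(1-w)\lambda-2(2-w)\lambda^2\leq\frac{(1-w)^2}{8(2-w)}\leq\frac{1-w}{16}\ .
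\]
Together with Proposition \ref{prop:gradient}, this gives
\[
\frac{|\nabla w|^2}{w}-\frac{39}{10}w-(1-w)(1-\lambda)\leq-\frac{16}5w^2+\frac{55}{16}w-\frac{15}{16}\ .
\]
The last polynomial is negative, since $(55/16)^2<12$.
\end{proof}

\section{Variation of the Hilbert length}

In this section we prove Theorem \ref{thmA}. We fix $t>0$ and $\gamma\neq1$, and write $\ell=\ell_{\rho_t}(\gamma)$.

\subsection{The structure equations along a chord}
Let $\alpha$ be a curve in $\widetilde S$ parametrized by $g$-arclength. We denote by $(e,\nu)$ the oriented orthonormal frame with $e=\alpha'$, and we set
\[
\nabla_ee=k\nu\ ,\qquad c=C(e,e,e)\ ,\qquad b=C(e,e,\nu)\ .
\]
Note that $b^2+c^2=\lambda^2/2<1/2$. Subscripts $e$ and $\nu$ will denote derivatives in these directions, and a prime the derivative along $\alpha$. By (\ref{eq:hess}), for every linear form $u$ the column vector $U=(u,u_e,u_\nu)$ solves
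\begin{equation}\label{eq:ODE}
U'=MU\ ,\qquad M=\begin{pmatrix}0&1&0\\1&c&b+k\\0&b-k&-c\end{pmatrix}\ .
\end{equation}
If $\alpha$ is a chord of $\Omega$, then a non-zero linear form vanishes along $\alpha$, and hence $k=-b$.

We apply this to the axis of $\gamma$, oriented towards the attracting point, and define
\[
x=(\log u_+)_e\ ,\qquad r=(\log u_+)_\nu\ ,\qquad y=-(\log u_-)_e\ ,\qquad s=(\log u_-)_\nu\ .
\]
These functions are periodic, and (\ref{eq:ODE}) gives
\begin{equation}\label{eq:riccati}
\begin{aligned}
x'&=1+cx-x^2\ ,&\qquad r'&=2bx-(x+c)r\ ,\\
y'&=-1+cy+y^2\ ,&\qquad s'&=-2by+(y-c)s\ .
\end{aligned}
\end{equation}
We write $\oint$ for the integral over the period corresponding to $\gamma$, with respect to arclength. Thus $\oint x=\log\mu_1>0$ and $\oint y=-\log\mu_3>0$. We will use the abbreviations
\[
D=x+y\ ,\qquad E=x-y\ ,\qquad z=xy-1\ ,
\]
so that $2\ell=\oint D$ and $D^2-4=E^2+4z$.

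\begin{lemma}\label{lm:bounds}
Along the axis,
\begin{equation}\label{eq:range}
\tfrac1{\sqrt2}\leq x,y\leq\sqrt2\ ,\qquad x^2+r^2\leq2\ ,\qquad y^2+s^2\leq2\ .
\end{equation}
\end{lemma}
\begin{proof}
Let $u$ be a linear form which is positive on $f(\widetilde S)$. Since $g$ is complete, every chord of $\Omega$ is parametrized by arclength on all of $\R$. Along a chord, $p=(\log u)'$ solves $p'=1+cp-p^2$. Wherever $p>\sqrt2$ we have
\[
p'\leq-(p-\sqrt2)\left(p+\tfrac1{\sqrt2}\right)\ ,
\]
so $p$ would blow up in finite backward time. Hence $p\leq\sqrt2$. There is a chord through every point in every direction, thus $|\nabla\log u|\leq\sqrt2$. This proves the last two inequalities.

Since $x'=1$ wherever $x=0$, the periodic function $x$ never vanishes, and so it is positive. At its minimum $x^2-cx-1=0$, which gives $x\geq1/\sqrt2$. The argument for $y$ is the same.
\end{proof}

\begin{prop}\label{prop:variation}
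We have $2\dot\ell=\oint\omega$, where
\[
\omega=\frac1D\left[w(1+xy)+(1-w)\big(cE+b(r+s)\big)-\frac12w_\nu(r+s)\right]\ .
\]
\end{prop}
\begin{proof}
We keep the parametrized curve $\alpha$ fixed and vary the parameter of the ray. The system (\ref{eq:ODE}), with $M$ multiplied by the speed of $\alpha$, still has the eigenvalues of the holonomy of $\gamma$ as its Floquet multipliers. The speed has derivative $w/2$. The cubic form is linear in $t$, so the products of $c$ and $b$ with the speed have derivatives $(1-w)c$ and $(1-w)b$. By the formula for geodesic curvature under a conformal change, the product of $k$ with the speed has derivative $-w_\nu/2$. The derivative of the coefficient matrix is therefore
\[
\dot M=\begin{pmatrix}0&w/2&0\\ w/2&(1-w)c&(1-w)b-w_\nu/2\\0&(1-w)b+w_\nu/2&-(1-w)c\end{pmatrix}\ .
\]
Let $U$ be a Floquet solution with simple multiplier $\mu$, and let $V$ be a non-zero row vector that annihilates the other two Floquet solutions. By variation of constants,
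\[
\frac{\dot\mu}{\mu}=\oint\frac{V\dot MU}{VU}\ .
\]
The Floquet solutions for $\mu_1$, $\mu_2$ and $\mu_3$ are pointwise proportional to $(1,x,r)$, $(0,0,1)$ and $(1,-y,s)$. We can thus take $V=(y,1,0)$ for $\mu_1$ and $V=(x,-1,0)$ for $\mu_3$. This gives
\begin{align*}
\frac{\dot\mu_1}{\mu_1}&=\oint\frac1D\left[\frac w2(1+xy)+(1-w)(cx+br)-\frac12w_\nu r\right]\ ,\\
-\frac{\dot\mu_3}{\mu_3}&=\oint\frac1D\left[\frac w2(1+xy)+(1-w)(-cy+bs)-\frac12w_\nu s\right]\ ,
\end{align*}
and we add the two identities.
\end{proof}

\subsection{Correction by an exact term}
The part of $\omega$ that contains $b$ and $c$ has no sign. To correct it, we introduce the periodic functions
\[
\Phi=\frac18\left(x^2+r^2-y^2-s^2\right)\qquad\text{and}\qquad m=\frac ED\ .
\]
By (\ref{eq:riccati}), they satisfy $m'=-2z/D$ and
\begin{equation}\label{eq:Phi}
-4\Phi'=x^3+y^3-D+xr^2+ys^2+c\,(r^2-s^2-ED)-2b\,(xr+ys)\ .
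\end{equation}
We also set
\begin{align*}
R&=\frac{cE+b(r+s)}D-\Phi'+\frac12m'\ ,\\
R_0&=\frac{xr^2+ys^2}4+R_1\ ,\qquad\text{where}\quad R_1=\frac{(D^2+z)E^2+4z^2}{4D}\ .
\end{align*}

\begin{lemma}\label{lm:remainder}
We have $R\geq(1-\lambda)R_0\geq0$.
\end{lemma}
\begin{proof}
Let $\xi=\frac1D-\frac x2$ and $\eta=\frac1D-\frac y2$. Then
\[
\eta^2-\xi^2=\frac ED-\frac{ED}4\ ,\qquad \xi^2+\eta^2=\frac{(E^2+4z)^2}{8D^2}+\frac{E^2}8\ .
\]
From (\ref{eq:Phi}) and the identity $x^3+y^3-D=D(E^2+z)$, we obtain
\begin{equation}\label{eq:R}
R=R_0+c\left(\frac{r^2-s^2}4+\eta^2-\xi^2\right)+b\,(r\xi+s\eta)\ .
\end{equation}
We fix $x,y,r,s$ and regard the right-hand side as an affine function of $(b,c)$. We claim that it is non-negative on the whole disk $b^2+c^2\leq1/2$. The lemma follows from this claim, because the value at the origin is $R_0$ and the actual point $(b,c)$ is $\lambda$ times a point of the boundary circle.

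Since $D\geq\sqrt2$ and $E^2/4+z=D^2/4-1$, we have
\[
\frac{4D}{\sqrt2}(\xi^2+\eta^2)\leq\frac{(E^2+4z)^2}4+\frac{D^2E^2}4=\left(\frac{D^2}2-1+z\right)E^2+4z^2\leq4DR_1\ .
\]
Using also $x,y\geq1/\sqrt2$, we see that (\ref{eq:R}) is bounded below by
\[
\left[\left(\tfrac1{\sqrt2}+c\right)\frac{r^2}4+br\xi+\left(\tfrac1{\sqrt2}-c\right)\xi^2\right]
+\left[\left(\tfrac1{\sqrt2}-c\right)\frac{s^2}4+bs\eta+\left(\tfrac1{\sqrt2}+c\right)\eta^2\right]\ .
\]
The two brackets are quadratic forms in $(r/2,\xi)$ and in $(s/2,\eta)$, with trace $\sqrt2$ and determinant $\frac12-b^2-c^2\geq0$. This proves the claim.
\end{proof}

We now define
\[
\Theta=(1-w)\Phi-\frac{1+w}2\,m\ ,\qquad \Lambda=3-xy\ ,\qquad \Xi=E+2D\Phi\ .
\]
Substituting the definition of $R$ into $\omega$ and using $m'=-2z/D$, we find
\begin{equation}\label{eq:omega}
\omega=\Theta'+(1-w)R+\frac{2w\Lambda+w_e\,\Xi-w_\nu(r+s)}{2D}\ .
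\end{equation}
It remains to bound the coefficients of $\nabla w$ in this formula.

\begin{lemma}\label{lm:coefficients}
Let $N=\sqrt{\Xi^2+(r+s)^2}$. Then $N\leq\Lambda$ and $N^2\leq8D\Lambda R_0$.
\end{lemma}
\begin{proof}
We only use the inequalities (\ref{eq:range}). They imply $D\leq3x$, hence
\begin{equation}\label{eq:nine}
D^2(2-x^2)\leq9x^2(2-x^2)\leq9\ ,
\end{equation}
and the same holds with $y$ in place of $x$.

For the first inequality, we fix $x$ and $y$ and view $\Xi^2+2r^2+2s^2$, which is at least $N^2$, as a function of $(r^2,s^2)\in[0,2-x^2]\times[0,2-y^2]$. Its partial derivatives are $2\pm D\Xi/2$. They are positive, because on this rectangle
\[
D|\Xi|\leq|x^2-y^2|+\frac{D^2}4\big(2-\min(x,y)^2\big)\leq\frac32+\frac94<4\ .
\]
The maximum is thus attained at the corner $(2-x^2,2-y^2)$, where $\Phi=0$. Therefore
\[
N^2\leq E^2+2(4-x^2-y^2)=\Lambda^2-z^2-E^2\leq\Lambda^2\ .
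\]

For the second inequality, let $v=D^2/4\in[\frac12,2]$, so that $\Xi=(1+v)E+\frac D4(r^2-s^2)$. By (\ref{eq:nine}),
\[
N^2\leq\frac43(1+v)^2E^2+\frac{D^2}4(r^4+s^4)+2(r^2+s^2)\leq\frac43(1+v)^2E^2+\frac{17}4(r^2+s^2)\ .
\]
On the other hand, $\Lambda\geq3-v$ and $z\geq-\frac12$, hence
\[
8D\Lambda R_0\geq2(3-v)\left(4v-\tfrac12\right)E^2+2D\Lambda\,(xr^2+ys^2)\ .
\]
We compare the coefficients. The function $2(3-v)(4v-\frac12)-\frac43(1+v)^2$ is concave and equals $\frac92$ and $3$ at the endpoints of $[\frac12,2]$, so it is positive. The function $xD\Lambda=x(x+y)(3-xy)$ is log-concave in each variable separately, so its minimum on the square $[1/\sqrt2,\sqrt2]^2$ is attained at a corner. Its values there are $\frac52$, $3$, $4$ and $6$. Thus $2xD\Lambda\geq5>\frac{17}4$, and the same bound holds for $2yD\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By Corollary \ref{cor:gradient} and Lemma \ref{lm:coefficients},
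\begin{align*}
|w_e\,\Xi-w_\nu(r+s)|\leq|\nabla w|N&\leq w\Lambda+\frac{|\nabla w|^2N^2}{4w\Lambda}\\
&\leq w\Lambda+\frac{39}{40}\,\frac{wN^2}{\Lambda}+(1-w)(1-\lambda)\frac{N^2}{4\Lambda}\\
&\leq\frac{79}{40}\,w\Lambda+2D(1-w)(1-\lambda)R_0\ .
\end{align*}
We insert this in (\ref{eq:omega}) and apply Lemma \ref{lm:remainder}, recalling that $0<w\leq2/3$. Since $\Lambda\geq1$ and $D^2\leq8$, we obtain
\[
\omega-\Theta'\geq\frac{w\Lambda}{80D}\geq\frac{wD}{640}\ .
\]
The function $\Theta$ is periodic and $\oint D=2\ell$. Proposition \ref{prop:variation} then gives
\[
t\,\frac d{dt}\,\ell_{\rho_t}(\gamma)\geq\frac{\min_Sw}{640}\;\ell_{\rho_t}(\gamma)\ .
\]
By Lemma \ref{lm:w}, $\min_Sw$ is a positive continuous function of $t$.
\end{proof}

\section{Rays of quadratic differentials}

We now take $n=2$ and use the notation of Section \ref{sec:maximal}. Let $\alpha$ be the closed geodesic of length $\ell=\ell_{\rho_t}(\gamma)$, parametrized by arclength. In the coordinates (\ref{eq:G}) we write its velocity as $(v,\sigma')$, with $v$ tangent to $S$. The functions $\cs$ and $\sn$ are evaluated at $\sigma$.

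\begin{prop}\label{prop:quadratic}
We have
\[
\epsilon\,\dot\ell=\oint\left[\frac{\epsilon w}2\det(A)\,g(v,v)+\frac{(\sigma')^2}{\cs^2}+\frac{\sn^2}{\cs}\,g(Av,v)\right]\ .
\]
\end{prop}
\begin{proof}
The metrics $G_t$ have holonomy $\rho_t$, and $\alpha$ depends smoothly on $t$ because the extreme eigenvalues of $\rho_t(\gamma)$ are simple. A closed geodesic is a critical point of the length, so $\dot\ell=\frac12\oint\dot G(\alpha',\alpha')$. Since $B^2=\lambda^2\mathrm{Id}$,
\[
g(A\cdot,A\cdot)=\cs^2g+2\cs\sn\operatorname{Re}(tq)+\sn^2\lambda^2g\ .
\]
The three summands have logarithmic derivatives $w$, $1$ and $2-w$. Hence
\begin{equation}\label{eq:Gdot}
\dot G(\alpha',\alpha')=w\det(A)\,g(v,v)+2\sn\,g(Av,Bv)\ .
\end{equation}
Now $\cs B=\partial_\sigma A+\epsilon\sn\mathrm{Id}$, and the $\sigma$-component of the geodesic equation is $\sigma''=-\epsilon\,g(Av,(\partial_\sigma A)v)$. It follows that
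\[
\epsilon\sn\,g(Av,Bv)=-\frac{\sn}{\cs}\,\sigma''+\frac{\sn^2}{\cs}\,g(Av,v)\ .
\]
We substitute this in (\ref{eq:Gdot}) and integrate by parts, using $\partial_\sigma(\sn/\cs)=1/\cs^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
All the geodesics $\alpha$ lie in the compact set $S\times[-\sigma_0,\sigma_0]$. On this set $A$ is positive definite, $\cs>0$, and $\epsilon w>0$ by Lemma \ref{lm:w}. The integrand in Proposition \ref{prop:quadratic} is therefore at least $\delta_0(t)\big(g(Av,Av)+(\sigma')^2\big)$, for a positive continuous function $\delta_0$ independent of $\gamma$. Since $g(Av,Av)-\epsilon(\sigma')^2=1$, we get $\epsilon\dot\ell\geq\delta_0(t)\ell$. This gives both statements, with $\delta(t)=\delta_0(t)/t$.
\end{proof}

\section{Entropy and affine actions}

\subsection{Monotonicity of the entropy}
The bounds in Theorems \ref{thmA} and \ref{thmB} are uniform in $\gamma$, and so they pass to the growth rate of the length spectrum.

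\begin{proof}[Proof of Theorem \ref{thmC}]
Suppose first that $\epsilon=1$, and let $0<t_1<t_2$. Integrating the differential inequality, we find $\ell_{\rho_{t_2}}\geq e^{I}\ell_{\rho_{t_1}}$, where $I=\int_{t_1}^{t_2}\delta(t)\,dt$. By the definition of entropy, $\Ent(\rho_{t_2})\leq e^{-I}\Ent(\rho_{t_1})$. Letting $t_2\to t_1$, we conclude that
\[
\frac d{dt}\Ent(\rho_t)\leq-\delta(t)\,\Ent(\rho_t)<0\ .
\]
The entropy equals $1$ at $t=0$, and tends to $0$ as $t\to+\infty$ by \cite{Nie} and \cite{Tamburelli}. If $\epsilon=-1$, the same argument gives $\frac d{dt}\Ent(\rho_t)\geq\delta(t)\Ent(\rho_t)$. Every non-Fuchsian representation in the three families lies on a ray, which proves the last statement.
\end{proof}

In particular, the entropy can be used as a radial coordinate. Let $\mathbb S\Q^n(S)$ be the sphere bundle of $\Q^n(S)$, that is, the space of rays.

\begin{cor}
For $n=2,3$ and $\epsilon=1$, the map that sends $(X,q)$ to its ray and to the entropy of its holonomy is a mapping class group equivariant diffeomorphism from the complement of the zero section in $\Q^n(S)$ onto $\mathbb S\Q^n(S)\times(0,1)$.
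\end{cor}
\begin{proof}
The map is smooth and equivariant. By Theorem \ref{thmC}, it is bijective and its differential is invertible.
\end{proof}

\subsection{Proper affine actions}
The idea that a uniformly expanding or contracting deformation yields a proper affine action comes from \cite{GLM} and \cite{DGK}. We include the short argument needed here.

\begin{proof}[Proof of Theorem \ref{thmD}]
Write $\rho=\rho_t$ with $t>0$, and let $\kappa(\gamma)=\dot\rho(\gamma)\rho(\gamma)^{-1}$ be the tangent cocycle. The affine action is $\gamma\cdot Y=\Ad(\rho(\gamma))Y+\kappa(\gamma)$. Let $\Pi_\gamma$ be half the difference of the spectral projections of $\rho(\gamma)$ onto its top and bottom eigenlines. Then $\dot\ell(\gamma)=\tr(\Pi_\gamma\kappa(\gamma))$. Since $\Pi_\gamma$ commutes with $\rho(\gamma)$, we have
\begin{equation}\label{eq:margulis}
\dot\ell(\gamma)=\tr\big(\Pi_\gamma(\gamma\cdot Y-Y)\big)\qquad\text{for every }Y\in\mathfrak g\ .
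\end{equation}
Suppose that the action is not proper. Then there are distinct elements $\gamma_j$ and a bounded sequence $Y_j$ such that $\gamma_j\cdot Y_j$ is bounded. We pass to a subsequence and multiply the $\gamma_j$ on the left by a fixed element, so that $\gamma_j$ and $\gamma_j^{-1}$ converge to distinct points of $\partial\pi_1(S)$. Then $\ell_\rho(\gamma_j)\to+\infty$, and the $\Pi_{\gamma_j}$ are bounded by Section \ref{sec:entropy}. By (\ref{eq:margulis}), the sequence $\dot\ell(\gamma_j)$ is bounded. This contradicts Theorem \ref{thmA} or Theorem \ref{thmB}.
\end{proof}

\subsection{Rays of quartic differentials}
We conclude by explaining why Theorem \ref{thmA} does not carry over to the setting of \cite{OT}. Let $\rho_t$ be a lift to $\Sp(4,\R)$ of the Hitchin representation associated to $(X,tq)\in\Q^4(S)$, with $q\neq0$. Denote by $\pm l_1$ and $\pm l_2$, with $l_1>l_2>0$, the logarithms of the moduli of the eigenvalues of $\rho_t(\gamma)$. The length of $\gamma$ is $l_1$ in $\Sp(4,\R)$ and $l_1+l_2$ in $\SO_0(2,3)$. The following is a consequence of the first variation formula of Labourie and Wentworth (\cite{LW}).

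\begin{prop}\label{prop:quartic}
For each of the lengths $l_1$ and $l_1+l_2$, there is a closed curve whose length has negative derivative at $t=0$.
\end{prop}
\begin{proof}
Use a parallel unitary frame adapted to the hyperbolic geodesic $\gamma$. At $t=0$ the connection matrix is symmetric and tridiagonal, with zero diagonal and off-diagonal entries $\frac{\sqrt3}2,1,\frac{\sqrt3}2$. The unit eigenvectors for its two positive eigenvalues are $(1,\sqrt3,\sqrt3,1)/\sqrt8$ and $(\sqrt3,1,-1,-\sqrt3)/\sqrt8$. The harmonic metric is even in $t$, so only the entries $(1,4)$ and $(4,1)$ vary to first order. Hence at $t=0$
\[
\frac{dl_1}{dt}=c_0I_\gamma\ ,\qquad\frac{dl_2}{dt}=-3c_0I_\gamma\ ,\qquad\text{where}\quad I_\gamma=\int_\gamma\operatorname{Re}q(\gamma')\ ,
\]
for a constant $c_0\neq0$. It suffices to show that $I_\gamma$ takes both signs.

The function $\operatorname{Re}q$ on $T^1X$ has zero mean for the Liouville measure, which is the measure of maximal entropy, and it has positive variance (\cite{LW}). The pressure of $\tau\operatorname{Re}q$ therefore has a strict minimum at $\tau=0$. If all the $I_\gamma$ were non-negative, or all were non-positive, this pressure would be monotone in $\tau$, a contradiction.
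\end{proof}

\begin{rmk}
Up to scale, $3l_1+l_2$ is the only combination whose first variation vanishes for all curves. We leave open whether it increases along rays of quartic differentials.
\end{rmk}

\end{document}
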